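# Displacement supermodularity of entropy on graphs: sharp tensorisation and the curvature of the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gozlan, Roberto, Samson and Tetali proved that displacement convexity of entropy tensorises over products of graphs, along a binomial interpolation built from a generally non-optimal coupling. We prove tensorisation along optimal couplings. We also establish a stronger property, supermodularity of entropy along geodesics, which applies to $W_2$-optimal couplings and to exact midpoints. Its constant tensorises, and equals $2\log(1+2/n)$ on the $n$-cube for even $n$. Finally, we extend the dimension-free displacement convexity inequality from products to permutations and multislices. This raises the curvature bound for the symmetric group from order $n^{-2}$ to the optimal order $n^{-1}$, and proves a conjecture of Neeranartvong, Novak and Sothanaphan.

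## 1. Introduction

### 1.1 Notation

Graphs are finite and connected, with graph distance $d$. The reference probability measure $\mu$ has full support and is uniform when not specified. We write $H(\nu)=H(\nu|\mu)$ for relative entropy, $H(Z)$ for the relative entropy of the law of $Z$, and $S$ for Shannon entropy.

Given a coupling $\pi$ of $\nu_0,\nu_1$, let $(X,Y)\sim\pi$ and $D=d(X,Y)$. Let $\gamma=(\gamma_0,\dots,\gamma_D)$ be a uniformly chosen geodesic from $X$ to $Y$. The interpolation $\nu_t^\pi$ of [GRST] is the law of $\gamma_{\mathrm{Bin}(D,t)}$. Put
$$\bar H_t=(1-t)H(\nu_0)+tH(\nu_1).$$
For $c:G\times G\to\mathbb R^m$, define the weak cost
$$\mathcal I_c(\pi)=\mathbb E\big\|\mathbb E[c(X,Y)\mid X]\big\|_2^2+\mathbb E\big\|\mathbb E[c(X,Y)\mid Y]\big\|_2^2 .$$
On a product, $c=(d(x_k,y_k))_k$ gives Marton's cost, written $I_2^{(n)}+\bar I_2^{(n)}$ in [GRST].

For nonempty vertex sets $A,B$, let $d(A,B)=\min_{A\times B}d$. Let $M$ be the set of vertices at position $\lfloor \ell/2\rfloor$ or $\lceil \ell/2\rceil$ on a geodesic, of any length $\ell$, from a point of $A$ to a point of $B$. The inequality $\mathrm{BM}(K)$ states that
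$$\log|M|\ge\tfrac12\log|A|+\tfrac12\log|B|+\tfrac K8\,d(A,B)^2\qquad\text{for all }A,B.$$

### 1.2 Previous results

**Tensorisation.** The main theorem of [GRST] concerns the following property: for all $\nu_0,\nu_1$, some coupling satisfies
$$H(\nu_t^\pi)\le\bar H_t-Ct(1-t)\,\mathcal I_d(\pi).$$
If every factor has this property, then so does the product, with Marton's cost. The proof uses the Knothe–Rosenblatt coupling, which can be far from optimal. For the uniform measures on $\{0^n,1^n\}$ and $\{0^{n-1}1,1^{n-1}0\}$, it moves mass a distance $n-1$, although $W_1=1$. Samson's later tensorisation theorem [Sa] also uses this coupling. Rapaport and Samson [RS] tensorise sufficient local criteria.

**The cube.** Along a $W_1$-optimal coupling, Samson [Sa] obtains weak-cost inequalities, and curvature $4/n$ both for $W_1^2$ and for a cost asymptotic to $d^2$ at large distances. For the cost $d(d-1)$, as in (1) below, the criterion of [RS] gives $\kappa=-2\log(1-1/n)\sim 2/n$. These results use binomial interpolation.

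For exact midpoints, Ollivier and Villani [OV] proved $\mathrm{BM}(1/(2n))$, and an entropic version for the independent coupling. Yancey [Ya] extended $\mathrm{BM}(1/(2n))$ to products of complete graphs. Section 1.3 of [OV] asks for a version with optimal couplings, and for $t\ne1/2$. On $\mathbb Z$, an entropic inequality for rounded midpoints is proved in [GRST2].

**Permutations.** For the symmetric group $\mathfrak S_n$ with all transpositions, [Sa] announces $W_1$-curvature at least $4/n^2$. The pointwise criterion of [RS] gives the same order. Slices of the cube are treated in [Sa]. Neeranartvong, Novak and Sothanaphan [NNS] proved $\mathrm{BM}(4\log2/(n-1)^2)$ on $\mathfrak S_n$ and conjectured $\mathrm{BM}(c/(n-1))$.

### 1.3 New results

A *Markov segment* is a Markov chain $U-V-W$ of vertices such that $d(U,W)=2$ and, given $(U,W)$, the vertex $V$ is uniform among their common neighbours. Its *defect* is $H(U)+H(W)-2H(V)$. Let $\kappa(G,\mu)$ be the infimum of all defects. It is $+\infty$ when $G$ is complete.

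A set function $F$ is *supermodular* if $F(I+s+s')+F(I)\ge F(I+s)+F(I+s')$ for all distinct $s,s'\notin I$. Here $I+s=I\cup\{s\}$.

**Theorem 1 (supermodularity).** Let $0\le\kappa\le\kappa(G,\mu)$ be finite, let $N=\operatorname{diam}G$, and let $r\in\{1,2\}$. Any $\nu_0,\nu_1$ have a $W_r$-optimal coupling $\pi$ such that, with $k_I=|I\cap\{1,\dots,D\}|$, the function
$$F(I)=H(\gamma_{k_I})+\tfrac\kappa2\,\mathbb E[k_I(D-k_I)],\qquad I\subset[N],$$
is supermodular. Consequently, for all $t\in[0,1]$ and an independent uniform $\xi\in[0,1)$,
$$H(\nu_t^\pi)\le\bar H_t-\tfrac\kappa2t(1-t)\,\mathbb E[D(D-1)],\tag{1}$$
$$H(\gamma_{\lfloor tD+\xi\rfloor})\le\bar H_t-\tfrac\kappa2t(1-t)\,\mathbb E[D^2]+\tfrac\kappa8,\tag{2}$$
$$H(\gamma_{\lfloor D/2\rfloor})+H(\gamma_{\lceil D/2\rceil})\le H(\nu_0)+H(\nu_1)-\kappa\,\mathbb E\lfloor D^2/4\rfloor.\tag{3}$$

For $r=2$ we have $\mathbb E[D^2]=W_2^2(\nu_0,\nu_1)$. Thus (2) is the Lott–Sturm–Villani inequality, up to rounding.

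**Theorem 2 (sharp tensorisation).** Suppose $\kappa_k=\kappa(G_k,\mu_k)\ge0$ for $k=1,\dots,n$. Put $\omega_k=1/2$ if $G_k$ is complete, and $\omega_k=(1-e^{-\kappa_k/2})^{-1}\in(1,\infty]$ otherwise. Then
$$\kappa(G_1\square\cdots\square G_n,\ \mu_1\otimes\cdots\otimes\mu_n)\ge2\log\Big(1+\frac1{\omega_1+\dots+\omega_n}\Big).$$
In particular, every product measure on a product of $n$ complete graphs has $\kappa\ge2\log(1+2/n)$. Equality holds for the uniform measure on $\{0,1\}^n$ when $n$ is even.

Theorems 1 and 2 answer both questions of [OV].

For weak costs we use a specific optimal coupling, which need not be that of Theorem 1. Let $w(x,y)$ be the number of geodesics from $x$ to $y$, divided by $d(x,y)!$. The *canonical coupling* is the unique minimiser of $\sum\pi\log(\pi/w)$ among $W_1$-optimal couplings. It is the coupling of Léonard's zero-temperature bridge [Le1]. Say that $(G,\mu)$ satisfies $\mathrm{GC}(c)$ if, for all $\nu_0,\nu_1$ and $t$, the canonical coupling satisfies
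$$H(\nu_t^\pi)\le\bar H_t-t(1-t)\,\mathcal I_c(\pi).$$

**Theorem 3 (tensorisation along geodesics).** If each $(G_k,\mu_k)$ satisfies $\mathrm{GC}(c_k)$, then their product satisfies $\mathrm{GC}(c)$ with $c(x,y)=(c_k(x_k,y_k))_k$.

With $c_k=\sqrt{C_k}\,d$, this is the main theorem of [GRST] with the canonical $W_1$-geodesic in both hypothesis and conclusion. The factors treated in [GRST] are complete graphs. They satisfy the hypothesis with $C_k=1/2$ by [GRST, Proposition 4.1], since there every $W_1$-optimal coupling has $\pi(x,x)=\min(\nu_0(x),\nu_1(x))$ and so minimises the weak cost.

A *multislice* is the set of words of length $n$ with prescribed letter multiplicities. Two words are adjacent if they differ by swapping two letters. When all letters are distinct, this is $\mathfrak S_n$. Let $b_i(x,y)$ be the mean number of steps that change position $i$ along a uniform geodesic from $x$ to $y$. Throughout, put
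$$\theta=1-1/\sqrt2 .$$

**Theorem 4 (beyond products).**

(a) Every multislice satisfies $\mathrm{GC}(\sqrt{\theta/2}\;b)$. In particular, with $c=(\mathbf 1_{x_i\ne y_i})_i$, the canonical coupling satisfies
$$H(\nu_t^\pi)\le\bar H_t-\tfrac\theta2\,t(1-t)\max\Big\{\mathcal I_c(\pi),\ \tfrac8nW_1^2(\nu_0,\nu_1)\Big\}.$$

(b) Every multislice has $\kappa\ge8\theta/n$.

(c) The Cayley graph of a finite real reflection group of rank $r$, generated by all its reflections, has $\kappa\ge2\theta/r$.

So the dimension-free inequality of [GRST] holds for permutations, with the same cost and with $\theta/2>1/7$ in place of $1/2$.

**Corollary 5.** Products of $n$ complete graphs satisfy $\mathrm{BM}(2\log(1+2/n))$. Multislices satisfy $\mathrm{BM}(8\theta/n)$. In particular, the conjecture of [NNS] holds with $c=1$.

The table compares the constants. The upper bounds are proved in Section 7. For $\mathfrak S_n$ we determine the order, but not the leading constant.

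| Inequality | Previous | This paper | Upper bound |
|---|---|---|---|
| Cube, (1) | $\sim2/n$ | $2\log(1+2/n)$ | $(4+o(1))/n$ |
| Cube, BM | $1/(2n)$ | $2\log(1+2/n)$ | $(4+o(1))/n$ |
| $\mathfrak S_n$, (1) or its $W_1^2$ form | order $n^{-2}$ | $(8-4\sqrt2)/n$ | $(16+o(1))/n$ |
| $\mathfrak S_n$, BM | $4\log2/(n-1)^2$ | $(8-4\sqrt2)/n$ | $(16+o(1))/n$ |

## 2. Two elementary lemmas

The first is the standard argument behind Shearer's inequality.

**Lemma 6.** Let $F$ be supermodular on the subsets of $[N]$. If $I$ is a random set with $\mathbb P(s\in I)=t$ for every $s$, then $\mathbb EF(I)\le(1-t)F(\emptyset)+tF([N])$.

*Proof.* The increments of $F$ increase with the base set. Adding the elements of $I$ in increasing order gives $F(I)-F(\emptyset)\le\sum_{s\in I}\big(F([s])-F([s-1])\big)$. Take expectations. ∎

**Lemma 7.** Let $U-V-W$ and $U-V'-W$ be Markov chains. Suppose $T=(U,V,V',W)$ is determined by $(U,V,W)$, and also by $(U,V',W)$. Put
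$$\Delta_U=S(V|U)+S(V'|U)-S(T|U),$$
and define $\Delta_W$ in the same way. Then
$$S(V)+S(V')-S(U)-S(W)=\Delta_U+\Delta_W .$$
If any three entries of $T$ determine the fourth, this quantity is nonnegative.

*Proof.* The Markov property gives $S(V)=S(U,V)+S(V,W)-S(T)$, and likewise for $V'$. Add the two identities and subtract $S(U)+S(W)$. Under the last hypothesis, $\Delta_U$ and $\Delta_W$ are the conditional mutual informations of $V,V'$ given $U$ and given $W$. ∎

## 3. Proof of Theorem 1

**Step 1: the coupling.** Take $\psi(k)=k^2$ if $r=2$, and $\psi(k)=k+\varepsilon k^2$ if $r=1$. The transport polytope has finitely many vertices. So in the second case, for small $\varepsilon>0$, every minimiser of $\mathbb E\psi(D)$ is $W_1$-optimal. In both cases the increments $\psi_s=\psi(s)-\psi(s-1)$ are positive and strictly increasing.

Among random geodesics $\gamma$ with endpoint laws $\nu_0,\nu_1$, first minimise $\mathbb E\psi(D)$, and then maximise $S(\gamma)$ among the minimisers. The resulting $\gamma$ is uniform given its endpoints. Write $Z_I=\gamma_{k_I}$.

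**Step 2: a Markov property.** We claim that
$$Z_{I'}-Z_I-Z_{I''}\ \text{ is a Markov chain whenever }I'\subset I\subset I''.\tag{4}$$

Put $J=[N]\setminus I$. Let $\psi_I(k)$ be the sum of $\psi_s$ over the $k$ smallest elements of $I$, and define $\psi_J$ similarly. Then $\psi_I(k)+\psi_J(l)$ is a sum of $k+l$ distinct increments, so
$$\psi_I(k)+\psi_J(l)\ge\psi(k+l),\quad\text{with equality iff }k=|I\cap[k+l]|.\tag{5}$$

Cut $\gamma$ at $Z_I$ into two paths $\alpha,\beta$. Their lengths $|\alpha|,|\beta|$ give equality in (5). Given $Z_I$, sample $\alpha',\beta'$ independently from the conditional laws of $\alpha,\beta$. Their concatenation $\gamma'$ has endpoints $X'\sim\nu_0$ and $Y'\sim\nu_1$, and
$$\mathbb E\psi(d(X',Y'))\le\mathbb E\psi(|\alpha'|+|\beta'|)\le\mathbb E\big[\psi_I(|\alpha'|)+\psi_J(|\beta'|)\big]=\mathbb E\psi(D).$$
By optimality, both inequalities are equalities. So $\gamma'$ is a cost-minimising random geodesic, and by (5) its cutting point is determined by its length. Hence
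$$S(\gamma')=S(Z_I)+S(\alpha|Z_I)+S(\beta|Z_I)\ge S(\alpha,\beta)=S(\gamma).$$
Maximality of $S(\gamma)$ forces equality. Thus $\alpha$ and $\beta$ are independent given $Z_I$.

The set $I\cap[D]$ consists of the $|\alpha|$ smallest elements of $I$. So $k_{I'}$ and $Z_{I'}$ are functions of $\alpha$. In the same way, $J\cap[D]$, $D-k_{I''}$ and $Z_{I''}$ are functions of $\beta$. This proves (4).

**Step 3: second differences.** Take $s<s'$ outside $I$, and put
$$U=Z_I,\quad V=Z_{I+s},\quad V'=Z_{I+s'},\quad W=Z_{I+s+s'},\quad E=\{D\ge s'\}.$$
On $E$ we have $d(U,W)=2$, and $V=V'$ is a common neighbour of $U$ and $W$. On $E^c$ we have $V'=U$ and $V=W$. In particular,
$$E=\{V'\ne U\}=\{V\ne W\}.$$
By (4), the identity of Lemma 7 applies.

Since $\mathbf 1_E$ is a function of $(U,V')$, conditioning on it leaves $S(V'|U)-S(T|U)$ unchanged. It can only decrease $S(V|U)$. With superscripts denoting conditional laws, this gives
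$$\Delta_U\ge\mathbb P(E)\Delta_U^E+\mathbb P(E^c)\Delta_U^{E^c}=\mathbb P(E)\Delta_U^E,$$
where the equality holds because $T=(U,V,U,V)$ on $E^c$. Since $\mathbf 1_E$ is also a function of $(V,W)$, the same argument gives $\Delta_W\ge\mathbb P(E)\Delta_W^E$.

If $\mathbb P(E)>0$, then $(U,V,W)$ is a Markov segment under $\mathbb P(\cdot|E)$. Indeed, conditioning on an event determined by $(V,W)$ preserves the Markov property. Also, an interior vertex of a uniform geodesic, given all the other vertices, is uniform among the common neighbours of its predecessor and successor.

Now apply Lemma 7 under both $\mathbb P$ and $\mathbb P(\cdot|E)$. Since $\mu(U)\mu(W)=\mu(V)\mu(V')$ on $E^c$, we obtain
$$H(U)+H(W)-H(V)-H(V')\ge\mathbb P(E)\big(H^E(U)+H^E(W)-2H^E(V)\big)\ge\kappa\,\mathbb P(E).$$
The corresponding second difference of $k_I(D-k_I)$ is $-2\cdot\mathbf 1_E$. So $F$ is supermodular.

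**Step 4: consequences.** We have $F(\emptyset)=H(\nu_0)$ and $F([N])=H(\nu_1)$. Let $I$ be independent of $\gamma$, with $\mathbb P(s\in I)=t$ for all $s$. Then
$$\mathbb E[k_I(D-k_I)\mid D]=t(1-t)D^2-\operatorname{Var}(k_I\mid D).$$
Apply Lemma 6 to the following three choices, using convexity of $H$ in the first two.

- If elements are included independently, then $k_I\sim\mathrm{Bin}(D,t)$. This gives (1).
- If $I=\{s:\lfloor ts+\xi\rfloor>\lfloor t(s-1)+\xi\rfloor\}$, then $k_I=\lfloor tD+\xi\rfloor$, whose conditional variance is at most $1/4$. This gives (2).
- If $I$ is the set of even or of odd elements, each with probability $1/2$, we get (3). ∎

## 4. Proof of Theorem 2

Let $(U,V,W)$ be a Markov segment in the product, with defect $\delta$. Let $i$ and $j$ be the coordinates changed by its first and second steps.

If $i\ne j$, then $U$ and $W$ have exactly two common neighbours, $V$ and $V'$. If $i=j$, all their common neighbours agree with them outside coordinate $i$. Since $V$ is uniform given $(U,W)$,
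$$(U,W,i,j)\ \text{ and }\ (U,W,j,i)\ \text{ have the same law.}\tag{6}$$

**Step 1: conditioning on the directions.** Let $\delta_{kl}$ be the value of $H(U)+H(W)-2H(V)$ under the conditional law given $(i,j)=(k,l)$. This conditional law is still Markov. We have
$$2S(V)-S(U)-S(W)=S(V|U)-S(U|V)+S(V|W)-S(W|V).$$
The chain rule and the Markov property give
$$S(V|U)\ge S(i|U)+S(V|U,i,j),\qquad S(U|V)=S(i|V)+S(U|V,i,j),$$
and the same relations hold with $(W,j)$ in place of $(U,i)$. The terms involving $\log\mu$ are linear in the law. Hence
$$\delta\ge S(i|U)+S(j|W)-S(i|V)-S(j|V)+\mathbb E\,\delta_{ij}.\tag{7}$$

Given $i=j=k$ and the other coordinates, $(U_k,V_k,W_k)$ is a Markov segment of $G_k$. The chain rule therefore gives $\delta_{kk}\ge\kappa_k$.

Now let $k\ne l$. The values $(k,l)$ and $(l,k)$ are equally likely. The law of $(U,V',W)$ given $(k,l)$ is that of $(U,V,W)$ given $(l,k)$, so it is Markov. Any three corners of the square determine the fourth, and $\mu(U)\mu(W)=\mu(V)\mu(V')$. So Lemma 7 gives $\delta_{kl}+\delta_{lk}\ge0$.

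Put $\Lambda_{kk}=e^{-\kappa_k/2}$, and $\Lambda_{kl}=1$ for $k\ne l$. We have shown that $\mathbb E\,\delta_{ij}\ge-2\,\mathbb E\log\Lambda_{ij}$.

**Step 2: two bounds on $\Sigma=e^{-\delta/2}$.** Define
$$\alpha_k=\mathbb P(i=k|U),\quad\beta_k=\mathbb P(j=k|W),\quad u_k=\mathbb P(i=k|V),\quad v_k=\mathbb P(j=k|V).$$
By (7) and then (6),
$$\log\Sigma\le\mathbb E\log\Big(\Lambda_{ij}\sqrt{\frac{\alpha_i\beta_j}{u_iv_j}}\Big)=\mathbb E\log\Big(\Lambda_{ij}\sqrt{\frac{\alpha_j\beta_i}{u_iv_j}}\Big).\tag{8}$$

Let $P_{kl}=\mathbb E[\mathbf 1_{i=k}\alpha_l|V]$ and $Q_{kl}=\mathbb E[\mathbf 1_{j=l}\beta_k|V]$. Each of these arrays sums to $1$. By Cauchy–Schwarz,
$$\mathbb E[\mathbf 1_{i=k}\sqrt{\alpha_l}\,|V]\le\sqrt{u_kP_{kl}},\qquad\mathbb E[\mathbf 1_{j=l}\sqrt{\beta_k}\,|V]\le\sqrt{v_lQ_{kl}}.$$
Given $V$, the pairs $(U,i)$ and $(W,j)$ are independent. Put $x_k=\sqrt{P_{kk}}$ and $y_k=\sqrt{Q_{kk}}$. Jensen's inequality, applied to the first expression in (8) with $\Lambda\le1$, gives
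$$\Sigma\le\mathbb E\Big[\sum_kx_k\sum_ly_l\Big].\tag{9}$$
Applied to the second expression and followed by AM–GM, it gives
$$\Sigma\le\mathbb E\sum_{k,l}\Lambda_{kl}\sqrt{P_{kl}Q_{kl}}\le1-\tfrac12\,\mathbb E\sum_k(1-\Lambda_{kk})(x_k^2+y_k^2).\tag{10}$$

**Step 3: combining them.** Let $\Omega=\sum_k\omega_k$. If $\Omega=\infty$, then (10) gives $\delta\ge0$, as required. Otherwise, note that
$$\tfrac12(1-\Lambda_{kk})(x_k^2+y_k^2)\ge\frac{(x_k+y_k)^2}{4\omega_k}.$$
This is immediate when $G_k$ is not complete. When $G_k$ is complete, $\Lambda_{kk}=0$ and $u_kv_k=\mathbb P(i=j=k|V)=0$. Then $x_ky_k=0$, and equality holds.

By (10), Cauchy–Schwarz and (9),
$$1-\Sigma\ge\frac1{4\Omega}\,\mathbb E\Big(\sum_kx_k+\sum_ky_k\Big)^2\ge\frac\Sigma\Omega .$$
This says that $\delta\ge2\log(1+1/\Omega)$.

For sharpness, let $n$ be even. A uniform increasing path in $\{0,1\}^n$ from weight $n/2-1$ to weight $n/2+1$ is a Markov segment. Its defect is
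$$2\log\binom n{n/2}-2\log\binom n{n/2-1}=2\log(1+2/n).\qquad∎$$

## 5. Proof of Theorem 3

Write $[x,y]$ for the set of vertices lying on geodesics from $x$ to $y$. Given a 1-Lipschitz function $\phi$, write $x\preceq y$ if $\phi(y)-\phi(x)=d(x,y)$. The triangle inequality gives
$$x\preceq z\preceq y\iff x\preceq y\ \text{ and }\ z\in[x,y].\tag{11}$$
Counting geodesics through $z$, the interpolation between two Dirac masses is
$$\nu_t^{x,y}(z)=\frac{w(x,z)w(z,y)}{w(x,y)}\,t^{d(x,z)}(1-t)^{d(z,y)}\,\mathbf 1_{z\in[x,y]}.\tag{12}$$
Product forms like the following one go back to Léonard and Hillion [Le1, Hi].

**Lemma 8.** A coupling is canonical if and only if
$$\pi(x,y)=f(x)\,w(x,y)\,\mathbf 1_{x\preceq y}\,g(y)\tag{13}$$
for some $f,g\ge0$ and some 1-Lipschitz $\phi$.

*Proof.* Suppose (13) holds. Then $\phi$ certifies that $\pi$ is $W_1$-optimal, and every optimal $\pi'$ is supported on $\{x\preceq y\}$. For such $\pi'$,
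$$\sum\pi'\log(\pi'/w)=H(\pi'|\pi)+\nu_0(\log f)+\nu_1(\log g).$$
So $\pi$ is canonical.

For the converse, we use strict complementarity in linear programming [GT]. It provides an optimal coupling $\pi^*$ and functions $u,v$ on the supports of $\nu_0,\nu_1$ such that $v(y)-u(x)\le d(x,y)$, with equality exactly on $\operatorname{supp}\pi^*$.

Put $\phi(z)=\min_x(u(x)+d(x,z))$. This function is 1-Lipschitz, with $\phi\le u$ and $\phi\ge v$ on the respective supports. Evaluating on $\operatorname{supp}\pi^*$ forces $\phi=u$ and $\phi=v$ there. So the optimal couplings are exactly the couplings supported on
$$\operatorname{supp}\pi^*=\{(x,y)\in\operatorname{supp}\nu_0\times\operatorname{supp}\nu_1:x\preceq y\}.$$
The canonical coupling is positive on this set, because $s\log s$ has slope $-\infty$ at $0$. Lagrange multipliers for the marginal constraints now give (13). ∎

Let $\pi$ be canonical on the product, written as in (13). Geodesics in a product are shuffles of geodesics in the factors. Hence $w=\prod_kw_k$, and (12) gives $\nu_t^{x,y}=\bigotimes_k\nu_t^{x_k,y_k}$, as observed in [GRST].

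For $\mathbf t\in[0,1]^n$, let $Z^{\mathbf t}$ have independent coordinates given $(X,Y)$, with laws $\nu_{t_k}^{X_k,Y_k}$. Put $h(\mathbf t)=H(Z^{\mathbf t})$.

**One coordinate at a time.** Fix $k$. Write $x=(x_k,x')$, and let $Z'$ be $Z^{\mathbf t}$ with coordinate $k$ removed. By (11)–(13), the law of $(X,Z',Y)$ has the form
$$\tilde f(x,z')\;w_k(x_k,y_k)\,\mathbf 1_{(x_k,z')\preceq(y_k,z')}\;\tilde g(z',y),$$
where
$$\tilde f(x,z')=f(x)\,\mathbf 1_{x\preceq(x_k,z')}\prod_{l\ne k}w_l(x_l,z_l)\,t_l^{d(x_l,z_l)}$$
and $\tilde g$ is defined symmetrically.

Two facts follow, conditionally on $Z'=z'$. First, the law of $(X_k,Y_k)$ is canonical on $G_k$, by Lemma 8 with the function $\phi(\cdot,z')$. Second, $X-X_k-Y_k-Y$ is a Markov chain. Writing $c_k=c_k(X_k,Y_k)$, the second fact and Jensen's inequality give
$$\mathbb E\|\mathbb E[c_k|X_k,Z']\|^2=\mathbb E\|\mathbb E[c_k|X,Z']\|^2\ge\mathbb E\|\mathbb E[c_k|X]\|^2,$$
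and likewise for $Y$.

Apply $\mathrm{GC}(c_k)$ conditionally on $Z'$, and use the chain rule for relative entropy:
$$h(\mathbf t)\le(1-t_k)\,h(\mathbf t|_{t_k=0})+t_k\,h(\mathbf t|_{t_k=1})-t_k(1-t_k)\,\mathcal I_{c_k}(\pi).$$
Iterating over $k$ from $\mathbf t=(t,\dots,t)$ gives
$$H(\nu_t^\pi)\le\mathbb E\,h(\mathbf 1_I)-t(1-t)\,\mathcal I_c(\pi),\tag{14}$$
where $I$ contains each coordinate independently with probability $t$.

**The corners.** The vertex $Z^I=Z^{\mathbf 1_I}$ agrees with $Y$ on $I$ and with $X$ elsewhere. By (11) and (13), the law of $(X,Z^I,Y)$ is
$$\big[f(x)w(x,z)\mathbf 1\{x\preceq z,\ x=z\text{ off }I\}\big]\cdot\big[w(z,y)g(y)\mathbf 1\{z\preceq y,\ z=y\text{ on }I\}\big].$$
So $X-Z^I-Y$ is Markov for every $I$.

For distinct $k,l\notin I$, the quadruple $(U,V,V',W)=(Z^I,Z^{I+k},Z^{I+l},Z^{I+k+l})$ therefore satisfies all the hypotheses of Lemma 7. Also $\mu(U)\mu(W)=\mu(V)\mu(V')$. Thus $I\mapsto h(\mathbf 1_I)$ is supermodular. Lemma 6 gives $\mathbb E\,h(\mathbf 1_I)\le\bar H_t$, and (14) completes the proof. ∎

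## 6. Proof of Theorem 4

### 6.1 A local inequality

A *block system* on $G$ is a family of subgraphs, called blocks, each isomorphic to some $K_{m,m}$ with $m\ge2$. We require that two distinct edges $xz,zy$ lie in at most one common block, and in exactly one if $d(x,y)=2$.

For $p\ge0$ defined on the neighbours of $x$, put $|p|=\sum_zp(z)$ and
$$\Theta_x(p)=\sum_zp(z)^2+\theta\sum\nolimits^*p(z)p(z').$$
The starred sum runs over ordered pairs $z\ne z'$ such that $xz,xz'$ do not lie in a common block with $m=2$.

**Lemma 9.** Suppose $G$ has a block system. Let $R$ be a set of ordered pairs at distance two. Assume there are no $(x,y),(y,u)\in R$ such that $x,y,u$ have a common neighbour. Let $\mathcal T$ be the set of geodesics $(x,z,y)$ with $(x,y)\in R$.

Let $Q>0$ on $R$. For each vertex $x$, let $p_x,q_x\ge0$ be functions on its neighbours, with $p_x(z)q_y(z)>0$ on $\mathcal T$. Then
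$$\Phi:=\sum_x\big(|p_x|^2+|q_x|^2\big)+2\sum_{\mathcal T}Q(x,y)\Big(\log\frac{Q(x,y)}{p_x(z)q_y(z)}-1\Big)\ \ge\ \sum_x\big(\Theta_x(p_x)+\Theta_x(q_x)\big).$$

The passage to geometric means in the proof is taken from [RS], where a two-sided quantity is also defined. The new point is that sources and sinks must share one side of a block. This gives a gain whenever $m\ge3$.

*Proof.* The set $\mathcal T$ is partitioned by the choice of a block and one of its sides $C$. If $C'$ is the other side, the corresponding part consists of all $(x,z,y)$ with $(x,y)\in R\cap C^2$ and $z\in C'$. Fix one such part.

Let $\bar p_x,\bar q_x$ be the geometric means of $p_x,q_x$ over $C'$. For $x\in C$, AM–GM gives
$$P_x:=\sum_{z\ne z'\in C'}p_x(z)p_x(z')\ge m(m-1)\bar p_x^2,\qquad P'_x:=\sum_{z\ne z'\in C'}q_x(z)q_x(z')\ge m(m-1)\bar q_x^2 .$$
Since $Q(\log(Q/a)-1)\ge-a$, the $m$ geodesics of this part with endpoints $(x,y)$ contribute to $\Phi$ at least
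$$-2m\,\bar p_x\bar q_y\ge-\frac2{m-1}\sqrt{P_xP'_y}.$$

Let $C_-$ and $C_+$ be the sets of first and second entries of pairs in $R\cap C^2$. The hypothesis on $R$ makes them disjoint, so $|C_-||C_+|\le\lfloor m^2/4\rfloor$. By Cauchy–Schwarz and AM–GM, the whole part contributes at least
$$-\frac2{m-1}\sum_{x\in C_-}\sqrt{P_x}\sum_{y\in C_+}\sqrt{P'_y}\ \ge\ -\frac{\sqrt{\lfloor m^2/4\rfloor}}{m-1}\sum_{x\in C}(P_x+P'_x).$$
The coefficient is $1$ for $m=2$, is $1/\sqrt2$ for $m=3$, and is at most $2/3$ for $m\ge4$.

Each off-diagonal term of $|p_x|^2$ or $|q_x|^2$ occurs for at most one part. Summing over the parts proves the lemma. ∎

### 6.2 The block systems

**Multislices.** Label each edge by the pair $e$ of positions that it changes. We use two kinds of blocks.

- Two swaps with disjoint labels generate a $K_{2,2}$.
- The six rearrangements of three distinct letters in three given positions form a $K_{3,3}$.

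Two edges at a vertex with disjoint labels lie in exactly one block, which is of the first kind. If their labels overlap and the three letters involved are distinct, they lie in exactly one block, which is of the second kind. In the remaining case the edges lead from $aba$ to $baa$ and to $aab$. These edges lie in no common block, and their far endpoints are adjacent. So this is a block system.

Since $2\theta\le1$,
$$\Theta_x(p)=\sum_ep_e^2+\theta\sum_{|e\cap e'|=1}p_ep_{e'}\ \ge\ \theta\sum_{i=1}^n\Big(\sum_{e\ni i}p_e\Big)^2\ \ge\ \frac{4\theta}n|p|^2.\tag{15}$$

**Reflection groups.** Let $a_s\in\mathbb R^r$ be a unit root of the reflection $s$. Given a plane spanned by roots, the $m$ reflections with roots in that plane generate a dihedral group of order $2m$. Each of its left cosets induces a $K_{m,m}$. Take these cosets as blocks.

Two distinct reflections determine a unique plane, so this is a block system. If $m=2$, the two roots are orthogonal. With $\mathsf M=\sum_sp_s\,a_sa_s^{\mathsf T}$, we get
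$$\Theta_x(p)\ge\theta\sum_{s,s'}p_sp_{s'}\langle a_s,a_{s'}\rangle^2=\theta\operatorname{tr}(\mathsf M^2)\ge\frac\theta r(\operatorname{tr}\mathsf M)^2=\frac\theta r|p|^2.\tag{16}$$

### 6.3 Proof of (b) and (c)

Let $(U,V,W)$ be a Markov segment, and let $R$ be the support of $(U,W)$. Suppose $(x,y),(y,u)\in R$, and that $x,y,u$ have a common neighbour $z$. Then $\mathbb P(U=y,V=z)$ and $\mathbb P(V=z,W=y)$ are both positive. The Markov property gives $\mathbb P(U=W)>0$, a contradiction. So $R$ satisfies the hypothesis of Lemma 9.

Put $Q(x,y)=\mathbb P(U=x,V=z,W=y)$, which does not depend on the common neighbour $z$. Put also
$$p_x(z)=\frac{\mathbb P(U=x,V=z)}{\sqrt{\mathbb P(U=x)}},\qquad q_y(z)=\frac{\mathbb P(V=z,W=y)}{\sqrt{\mathbb P(W=y)}},$$
with $0/0=0$. Then $\sum_x|p_x|^2=\sum_y|q_y|^2=\sum_{\mathcal T}Q=1$. By the Markov property,
$$\frac{Q(x,y)}{p_x(z)q_y(z)}=\frac{\sqrt{\mathbb P(U=x)\mathbb P(W=y)}}{\mathbb P(V=z)}.$$
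Thus $\Phi=2S(V)-S(U)-S(W)$ is the defect. Lemma 9 with (15) or (16) bounds it below by $8\theta/n$ or $2\theta/r$, respectively. ∎

### 6.4 Proof of (a)

We first compute the second derivative of the entropy. Formulas of this kind appear in [Le2, Hi, Sa].

Write the canonical coupling as in (13), and let $L(x,y)=\mathbf 1\{d(x,y)=1,\ x\preceq y\}$. By (11),
$$e^{tL}(x,y)=w(x,y)\,t^{d(x,y)}\,\mathbf 1_{x\preceq y}.$$
By (12), the interpolation $\nu_t=\nu_t^\pi$ is the pointwise product $f_tg_t$, where $f_t=fe^{tL}$ and $g_t=e^{(1-t)L}g$. For $0<t<1$, the supports of $f_t$ and $g_t$ do not depend on $t$. The first is closed upwards for $\preceq$, and the second is closed downwards.

Fix $t\in(0,1)$. Let $R$ consist of the pairs $x\preceq y$ at distance two for which
$$Q(x,y):=f_t(x)g_t(y)>0.$$
If $(x,y),(y,u)\in R$, then $d(x,u)=4$, so the hypothesis of Lemma 9 holds. All vertices of geodesics in $\mathcal T$ lie in $\operatorname{supp}\nu_t$. For $x$ in that support, set
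$$p_x(z)=\sqrt{\nu_t(x)}\;L(x,z)\frac{g_t(z)}{g_t(x)},\qquad q_x(z)=\sqrt{\nu_t(x)}\;L(z,x)\frac{f_t(z)}{f_t(x)},$$
and set $p_x=q_x=0$ for other $x$.

From $\dot f_t=f_tL$ and $\dot g_t=-Lg_t$, and from the definitions, we get
$$\frac{\dot\nu_t(x)}{\sqrt{\nu_t(x)}}=|q_x|-|p_x|,\qquad\sum_x|p_x||q_x|=\sum_{\mathcal T}Q,\qquad\frac{Q(x,y)}{p_x(z)q_y(z)}=\frac{\sqrt{\nu_t(x)\nu_t(y)}}{\nu_t(z)}.$$
Moreover, for every function $\chi$,
$$\sum_x\ddot\nu_t(x)\chi(x)=\sum_{\mathcal T}Q(x,y)\big(\chi(x)-2\chi(z)+\chi(y)\big).$$
Summing over the support, we conclude that
$$\frac{d^2}{dt^2}H(\nu_t)=\sum\frac{\dot\nu_t^2}{\nu_t}+\sum\ddot\nu_t\log\nu_t=\Phi.\tag{17}$$

Let $L_i$ be the restriction of $L$ to the edges that change position $i$, and put $a_i=L_ig_t/g_t$ on $\operatorname{supp}\nu_t$. Let $Z=\gamma_{\mathrm{Bin}(D,t)}$. By (15) and Jensen's inequality,
$$\sum_x\Theta_x(p_x)\ge\theta\sum_i\mathbb E[a_i(Z)^2]\ge\theta\sum_i\mathbb E\big(\mathbb E[a_i(Z)|X]\big)^2.\tag{18}$$

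We claim that $L_iL=LL_i$. Both $(x,y)$ entries vanish unless $x\preceq y$ and $d(x,y)=2$. In that case they count the geodesics from $x$ to $y$ whose first step, respectively second step, changes position $i$. These counts agree within each block, because every vertex of a block meets each label of that block exactly once. This proves the claim.

It follows that
$$L_ie^L=\sum_{k\ge1}\frac1{k!}\sum_{l=0}^{k-1}L^lL_iL^{k-1-l},\qquad\text{and so}\qquad(L_ie^L)(x,y)=w(x,y)\,b_i(x,y)\,\mathbf 1_{x\preceq y}.$$
The law of $(X,Z)$ is $f(x)e^{tL}(x,z)g_t(z)$, and $L_ig_t$ vanishes wherever $g_t$ does. Therefore
$$\mathbb E[a_i(Z)\mathbf 1_{X=x}]=f(x)\big(e^{tL}L_ie^{(1-t)L}g\big)(x)=f(x)(L_ie^Lg)(x)=\sum_y\pi(x,y)\,b_i(x,y).$$
So the right side of (18) equals $\theta\,\mathbb E\|\mathbb E[b(X,Y)|X]\|^2$.

Time reversal gives the corresponding bound for $q$, with conditioning on $Y$. Lemma 9 and (17) now yield
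$$\frac{d^2}{dt^2}H(\nu_t)\ge\theta\,\mathcal I_b(\pi)\qquad(0<t<1).$$
Since $H(\nu_t)$ is continuous on $[0,1]$, this proves $\mathrm{GC}(\sqrt{\theta/2}\;b)$.

Finally, $b_i(x,y)\ge\mathbf 1_{x_i\ne y_i}$ gives $\mathcal I_b\ge\mathcal I_c$. The identity $\sum_ib_i=2d$ and Cauchy–Schwarz give $\mathcal I_b\ge8W_1^2/n$. ∎

## 7. Brunn–Minkowski inequalities and optimality

**Proof of Corollary 5.** Both constants in the statement are at most $4$. So by Theorems 2 and 4(b), it suffices to show that $\mathrm{BM}(\kappa)$ holds whenever $\mu$ is uniform and $0\le\kappa\le\min(4,\kappa(G,\mu))$.

Apply Theorem 1 to the uniform measures on $A$ and $B$. Let $\nu^-,\nu^+$ be the laws of $\gamma_{\lfloor D/2\rfloor},\gamma_{\lceil D/2\rceil}$, and let $\tau=\max_C|\nu^-(C)-\nu^+(C)|$. Their average $\bar\nu$ is supported on $M$. By Pinsker's inequality,
$$S(\bar\nu)-\tfrac12\big(S(\nu^-)+S(\nu^+)\big)=\tfrac12\big(H(\nu^-|\bar\nu)+H(\nu^+|\bar\nu)\big)\ge\tfrac12\tau^2.$$
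Together with (3), this gives
$$\log|M|\ge\tfrac12\log(|A||B|)+\tfrac\kappa2\,\mathbb E\lfloor D^2/4\rfloor+\tfrac12\tau^2.\tag{19}$$

Let $\ell=d(A,B)$, so that $D\ge\ell$. If $\ell$ is even, we are done.

Suppose $\ell$ is odd, and put $\rho=\mathbb P(D=\ell)$. On $\{D=\ell\}$, the set $\{z:d(z,A)<\ell/2\}$ contains $\gamma_{\lfloor D/2\rfloor}$ but not $\gamma_{\lceil D/2\rceil}$. Hence $\tau\ge2\rho-1$, and
$$\mathbb E\lfloor D^2/4\rfloor\ge\frac{\ell^2-1}4+(1-\rho)\ge\frac{\ell^2}4+\frac14-\frac\tau2 .$$
The last two terms of (19) therefore exceed $\kappa\ell^2/8$ by at least
$$\frac\kappa8-\frac{\kappa\tau}4+\frac{\tau^2}2\ge\frac\kappa8-\frac{\kappa^2}{32}\ge0.$$
This proves $\mathrm{BM}(\kappa)$. For the conjecture, note that $8\theta/n\ge1/(n-1)$ when $n\ge2$. ∎

**Upper bounds.** Let $\phi_n$ be 1-Lipschitz and asymptotically normal under the uniform measure, with variance $\sigma_n^2\to\infty$. For $u>0$, take
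$$A=\{\phi_n\le\mathbb E\phi_n-u\sigma_n\},\qquad B=\{\phi_n\ge\mathbb E\phi_n+u\sigma_n\}.$$
Then $d(A,B)\ge2u\sigma_n$ and $\mu(M)\le1$. So $\mathrm{BM}(K_n)$ forces
$$\tfrac12K_nu^2\sigma_n^2\le-\log\mathbb P(\mathcal N(0,1)>u)+o(1).$$
Letting $n\to\infty$ and then $u\to\infty$ gives $\limsup K_n\sigma_n^2\le1$. The same bound holds for the constant in (1), and in its analogue with $W_1^2$: test them at $t=1/2$ on the uniform measures on $A$ and $B$, and use $H\ge0$.

On the cube, take the Hamming weight, for which $\sigma_n^2=n/4$. On $\mathfrak S_n$, take the hypergeometric variable $\#\{i\le n/2:x_i\le n/2\}$, for which $\sigma_n^2\sim n/16$. This gives the last column of the table.
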